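# A short proof of the Naor–Ren theorem on finite subsets of $L_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Naor and Ren proved that for $p>2$ every $n$-point subset of $L_p$ embeds into Hilbert space with distortion $O(p^3\sqrt{\log n}\,\log\log n)$. We give a short, self-contained proof of the stronger bound $O(\sqrt{p\log n})$. The main step compares the displacement of a reversible random walk with its entropy. The same step gives their clustering and Lipschitz extension theorems, with the dependence on $p$ improved to $\sqrt p$.

## 1. Introduction

We write $c_2(X)$ for the least distortion of an embedding of a metric space $(X,d)$ into Hilbert space. Balls $B(x,r)$ are closed, $\log=\log_2$, $[K]=\{1,\dots,K\}$ and $s_+=\max\{s,0\}$. The symbol $\lesssim$ hides only universal constants.

### Previous results

Bourgain [5] proved that $c_2(X)\lesssim\log n$ for every $n$-point metric space. Whether subsets of $L_p$ do better when $p>2$ was open for a long time. A bound $o(\log n)$ was announced for $p<4$ by Bartal and Gottlieb [3], and was obtained for $p<3\sqrt e$ by Krauthgamer, Petruschka and Sapir [12]; see [16] for the history. Naor and Ren [16, Theorem 1.1] settled all $2<p<\infty$ by proving that every $n$-point set $X\subset L_p$ satisfies
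$$c_2(X)\lesssim p^3\sqrt{\log n}\,\log\log n. \tag{1}$$
They also bounded the separation modulus and the Lipschitz extension constant. Their bounds are $O(p^2\sqrt{\log n})$ for $n$-point subsets of $L_p$, and $O(p^2\sqrt{\log p}\sqrt{\log\lambda})$ for $\lambda$-doubling subsets. To my knowledge these are the best previous bounds, and theirs is the only previous proof of (1).

### New results

**Theorem 1.** *Let $2\le p<\infty$ and $n\ge2$. Every $n$-point set $X\subset L_p$ satisfies*
$$c_2(X)\le 1200\sqrt{(p-1)\log n}.$$
*More generally, $c_2(X)\le1200\,M\sqrt{\log n}$ for every $n$-point metric space that has Markov type 2 with constant $M$.*

This implies (1). It also proves Conjecture 1.2 of [16], which asserts that the distortion is $o(\log n)$ whenever $p=o(\log n)$.

The factor $\sqrt p$ is optimal in a bound of the form $C(p)\sqrt{\log n}$. Indeed, for $p=\log n$ every $n$-point metric space embeds into $\ell_p^n$ with distortion $2$, and expanders have $c_2\gtrsim\log n$ [14]. For fixed $p$, we do not close the gap to the known lower bound $(\log n)^{1/2-1/p}$ [16, Question 1.3].

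A metric space is *$\lambda$-doubling*, for an integer $\lambda\ge 2$, if every ball is covered by $\lambda$ balls of half the radius. An $n$-point space is $n$-doubling.

**Theorem 2.** *Let $2\le p<\infty$, let $\emptyset\ne D\subset L_p$ be $\lambda$-doubling, and put $L=\sqrt{p\log\lambda}$.*

*(a) For every $\Delta>0$, the set $\{x\in L_p:d(x,D)\le\Delta/10\}$ has a random partition into sets of diameter at most $\Delta$ that separates any two points $x,y$ with probability $\lesssim L\,d(x,y)/\Delta$. In particular, the separation modulus of $D$ is $O(L)$.*

*(b) Every $1$-Lipschitz map from $D$ to a Banach space has an $O(L)$-Lipschitz extension to $L_p$.*

This strengthens the upper bounds in Theorems 1.5, 1.9, 1.10, 1.12 and 1.14 of [16].

### Comparison of the proofs

The proof of (1) in [16] has three stages.

1. It constructs separating partitions. This uses a new inequality for the Mazur map, an induction on scales, the Johnson–Lindenstrauss lemma, Kirszbraun's theorem and random partitions of Euclidean space.
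2. It turns the partitions into single-scale embeddings. This uses the Markov type 2 property of $L_p$ [15] together with Ball's extension theorem [2].
3. It combines the scales, using padded partitions and the gluing theorem of Arora, Lee and Naor [1].

Of these ingredients we keep only Markov type 2, and we reprove it in Section 2. The new step is Lemma 4, which gives single-scale embeddings directly. After a greedy coloring, the scales are combined by an orthogonal sum. Sections 2–4 contain the entire proof of Theorem 1 and quote nothing beyond textbook facts.

### Sources of ideas

Dualizing a system of Lipschitz constraints to obtain a reversible Markov chain is Ball's idea [2]. Using entropy growth to compare walks with neighboring starting points is familiar from random walks on groups and graphs [4, 7]. Square roots of probability vectors are used in Yu's coarse embeddings [17], and colored nets in Assouad's embedding theorem [18]. Telescoping volume ratios come from [8, 11], and sorting points by local growth from [1, 16]. Section 5 also uses correlated sampling [10] in its exponential-clock form [6], and a Whitney-type extension as in [9, 13].

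## 2. Random walks in $L_p$

Let $Y$ be a finite set, let $\pi$ be a strictly positive probability vector on $Y$, and let $w_{xy}=w_{yx}\ge0$ be weights. Define
$$(Qf)(x)=\frac1{\pi_x}\sum_y w_{xy}\big(f(y)-f(x)\big),\qquad P_t=e^{tQ}.$$
The matrices $P_t$ are stochastic and satisfy $\pi_xP_t(x,y)=\pi_yP_t(y,x)$. All sums over $x,y$ below run over ordered pairs.

For $M\ge1$, say that a metric space $X$ has *property $\mathrm{MT}(M)$* if, for every finite $Y\subset X$, all such $\pi,w$, and all $t\ge0$,
$$\sum_{x,y}\pi_xP_t(x,y)\,d(x,y)^2\le M^2tS,\qquad\text{where } S=\sum_{x,y}w_{xy}\,d(x,y)^2. \tag{2}$$
This property passes to subsets.

Ball's *Markov type 2 with constant $M$* is the inequality $\mathbb E\,d(Z_0,Z_N)^2\le M^2N\,\mathbb E\,d(Z_0,Z_1)^2$ for images in $X$ of finite stationary reversible chains. It implies (2): apply it to the chain with matrix $P_{t/N}$ and let $N\to\infty$.

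The next lemma and its forward–backward martingale proof are due to Naor, Peres, Schramm and Sheffield [15], up to the constant.

**Lemma 3.** *For $2\le p<\infty$, the space $L_p$ has property $\mathrm{MT}(\sqrt{p-1})$.*

*Proof.* For $u,v\in L_p$ put $z=u+sv$ and $g(s)=\|z\|^2$. If $u,v$ are linearly independent, Hölder's inequality gives
$$g''(s)=2(p-1)\|z\|^{2-p}\!\int|z|^{p-2}v^2-2(p-2)\|z\|^{2-2p}\Big(\int|z|^{p-2}zv\Big)^2\le2(p-1)\|v\|^2.$$
If they are dependent, then $g''=2\|v\|^2$. In both cases
$$\|u+v\|^2\le\|u\|^2+g'(0)+(p-1)\|v\|^2,$$
and $g'(0)$ is linear in $v$. By conditioning and induction, finitely valued martingale differences $\xi_i$ therefore satisfy
$$\mathbb E\Big\|\sum_i\xi_i\Big\|^2\le(p-1)\sum_i\mathbb E\|\xi_i\|^2. \tag{3}$$

Fix $Y,\pi,w,t$; the $O(\cdot)$ terms in this proof may depend on them and on $p$. Let $Z_0,\dots,Z_N$ be the chain with matrix $P_{t/N}$ and initial law $\pi$. Its drift $b(x)=\sum_yP_{t/N}(x,y)(y-x)$ has norm $O(1/N)$. Put
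$$U=\sum_{i=1}^N\big(Z_i-Z_{i-1}-b(Z_{i-1})\big),\qquad V=\sum_{i=1}^N\big(Z_{i-1}-Z_i-b(Z_i)\big).$$

The summands of $U$ are martingale differences. For $x\ne y$ we have $\pi_xP_{t/N}(x,y)=tw_{xy}/N+O(N^{-2})$, so each summand has second moment $tS/N+O(N^{-2})$. By (3),
$$\mathbb E\|U\|^2\le(p-1)tS+O(1/N).$$
By reversibility, $V$ has the same law as $U$. Finally,
$$2(Z_N-Z_0)=U-V+b(Z_0)-b(Z_N),$$
so $(\mathbb E\|Z_N-Z_0\|^2)^{1/2}\le(\mathbb E\|U\|^2)^{1/2}+O(1/N)$. Since $\mathbb E\|Z_N-Z_0\|^2$ is the left side of (2), letting $N\to\infty$ finishes the proof. ∎

## 3. Smoothing a coloring

We show that any coloring can be replaced by a slowly varying distribution on colors, most of whose mass lies on colors that occur nearby. For a probability vector $\mu$, let $\sqrt\mu$ be its coordinatewise square root. This is a Euclidean unit vector.

**Lemma 4.** *Let $X$ have property $\mathrm{MT}(M)$, let $c:X\to[K]$ be any map, and let $r>0$. There are probability vectors $(\mu_x)_{x\in X}$ on $[K]$ such that, for all $x,y\in X$,*
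$$\mu_x\big(c(B(x,r))\big)\ge\frac45,\qquad \big\|\sqrt{\mu_x}-\sqrt{\mu_y}\big\|_2\le M\sqrt{2\log K}\;\frac{d(x,y)}r .$$

*Proof.* Put $\Lambda=5M^2\ln K/(2r^2)$, which is at most $2M^2\log K/r^2$. It suffices to find a family $\mu=(\mu_x)$ at which all the functions
$$g_x(\mu)=\frac45-\mu_x\big(c(B(x,r))\big),\qquad g_{xy}(\mu)=\big\|\sqrt{\mu_x}-\sqrt{\mu_y}\big\|_2^2-\Lambda\,d(x,y)^2$$
are nonpositive. These functions are continuous on the compact convex set of all families. They are convex, because $(\sqrt a-\sqrt b)^2=a+b-2\sqrt{ab}$ is convex.

By compactness, it suffices to satisfy finitely many constraints at a time. Passing to a subset of $X$ only shrinks the balls, so we may assume that $X$ is finite. The case $|X|=1$ is trivial.

**Duality.** Suppose there is no solution. Consider the set of vectors that dominate $\big((g_x(\mu))_x,(g_{xy}(\mu))_{x,y}\big)$ coordinatewise for some $\mu$. It is closed, convex and upward closed, and it does not contain $0$. Separating it from $0$ gives numbers $\pi_x,w_{xy}\ge0$ with
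$$\min_\mu\Big[\sum_x\pi_x\,g_x(\mu)+\sum_{x,y}w_{xy}\,g_{xy}(\mu)\Big]>0. \tag{4}$$
Since $g_{xy}=g_{yx}$, we may take $w$ symmetric. Since the functions are bounded, we may increase all the multipliers slightly to make them positive. We then rescale so that $\sum_x\pi_x=1$.

Let $P_t$ and $S>0$ be as in Section 2. We test (4) on the law of the color seen at time $t$ by the walk started at $x$:
$$\mu^t_x(i)=\sum_{y:\,c(y)=i}P_t(x,y),\qquad 0\le t\le T:=\frac{r^2}{5M^2S}.$$

**Displacement.** By (2) and Markov's inequality, the stationary walk at time $t\le T$ is farther than $r$ from its starting point with probability at most $1/5$. Hence $\sum_x\pi_xg_x(\mu^t)\le0$, and (4) forces
$$\sum_{x,y}w_{xy}\Big\|\sqrt{\mu^t_x}-\sqrt{\mu^t_y}\Big\|_2^2>\Lambda S\qquad(0\le t\le T). \tag{5}$$

**Entropy.** Consider the continuous function
$$h(t)=-\sum_x\pi_x\sum_{i\in c(X)}\mu_x^t(i)\ln\mu_x^t(i),$$
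which takes values in $[0,\ln K]$. For $t>0$ all the probabilities in this sum are positive. The equation $\frac d{dt}P_t=QP_t$ gives $\pi_x\frac d{dt}\mu^t_x=\sum_yw_{xy}(\mu^t_y-\mu^t_x)$. By the symmetry of $w$,
$$h'(t)=\frac12\sum_{x,y}w_{xy}\sum_{i\in c(X)}\big(\mu^t_x(i)-\mu^t_y(i)\big)\big(\ln\mu^t_x(i)-\ln\mu^t_y(i)\big).$$
Cauchy–Schwarz applied to $\int_b^as^{-1/2}\,ds$ gives $(a-b)(\ln a-\ln b)\ge4(\sqrt a-\sqrt b)^2$. Together with (5), this yields
$$h'(t)>2\Lambda S=\frac{\ln K}T\qquad(0<t\le T).$$
Thus $h(T)-h(0)>\ln K$, a contradiction. ∎

If $|X|=n$ and every point has its own color, then $x\mapsto r\sqrt{\mu_x}$ is already a single-scale embedding. It is $M\sqrt{2\log n}$-Lipschitz, and it sends points at distance more than $2r$ to points at distance $\gtrsim r$. To sum over all scales, we use fewer colors wherever balls grow slowly.

## 4. Proof of Theorem 1

By Section 2, it suffices to treat an $n$-point space $X$ with property $\mathrm{MT}(M)$.

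**Lemma 5.** *Let $r>0$, let $m\ge1$ be an integer, and let $\emptyset\ne A\subset X$ satisfy $|B(a,38r)|\le2^m|B(a,2r)|$ for all $a\in A$. There is a map $f$ from $X$ to a Euclidean space such that:*

1. *$f(x)=0$ whenever $d(x,A)\ge r$;*
2. *$f$ is $3M\sqrt m$-Lipschitz;*
3. *$\|f(x)-f(y)\|_2\ge r/\sqrt5$ whenever $x\in A$, $y\in X$ and $12r<d(x,y)\le24r$.*

*Proof.* Let $N$ be a maximal subset of $A$ with pairwise distances greater than $4r$. The balls $B(a,2r)$, $a\in N$, are disjoint. Order $N$ so that their cardinalities are nonincreasing.

Suppose $a\in N$ has $k$ predecessors within distance $36r$. Then $B(a,38r)$ contains $k+1$ disjoint balls of cardinality at least $|B(a,2r)|$, so $k<2^m$. Greedy coloring therefore gives $c:N\to[2^m]$ such that distinct points within distance $36r$ have different colors.

Let $Y=\{x\in X:d(x,A)<r\}$. Give each $x\in Y$ the color of a nearest point of $N$, which lies within $5r$ of $x$. Apply Lemma 4 to $Y$. The resulting vectors satisfy
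$$\mu_x(I_x)\ge\frac45,\qquad\text{where } I_x=c\big(N\cap B(x,6r)\big).$$
Put $\theta(x)=(r-d(x,A))_+$. Define $f(x)=\theta(x)\sqrt{\mu_x}$ on $Y$, and $f=0$ outside $Y$. Property 1 is clear.

For $x,y\in Y$,
$$\|f(x)-f(y)\|_2\le|\theta(x)-\theta(y)|+r\big\|\sqrt{\mu_x}-\sqrt{\mu_y}\big\|_2\le\big(1+M\sqrt{2m}\big)\,d(x,y).$$
If either point lies outside $Y$, then $\|f(x)-f(y)\|_2=|\theta(x)-\theta(y)|\le d(x,y)$. This proves property 2.

Let $x,y$ be as in property 3, so that $\theta(x)=r$. If $y\notin Y$, then $\|f(x)-f(y)\|_2=r$. Suppose $y\in Y$. A point of $N\cap B(x,6r)$ and a point of $N\cap B(y,6r)$ are distinct and within distance $36r$. Hence $I_x\cap I_y=\emptyset$, and so $\mu_y(I_x)\le1/5$. Restricting to the coordinates in $I_x$ gives
$$\|f(x)-f(y)\|_2\ge r\sqrt{4/5}-r\sqrt{1/5}=r/\sqrt5.\qquad∎$$

**The embedding.** For $r\in\{2^k:k\in\mathbb Z\}$ and $m\in\{1,2,4,8,\dots\}$, let
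$$A_{r,m}=\Big\{a\in X:\ \frac m2<\log\frac{|B(a,38r)|}{|B(a,2r)|}\le m\Big\}.$$
Only finitely many of these sets are nonempty. For each nonempty one, take the map $f_{r,m}$ from Lemma 5, and form the orthogonal sum
$$F=\bigoplus_{r,m}f_{r,m}.$$

**Lower bound.** Given $x\ne y$, choose a dyadic $r$ with $12r<d(x,y)\le24r$. Name the points so that $|B(x,2r)|\le|B(y,2r)|$. These two balls are disjoint and lie in $B(x,38r)$, so $|B(x,38r)|\ge2|B(x,2r)|$. Thus $x\in A_{r,m}$ for some $m$, and property 3 gives
$$\|F(x)-F(y)\|_2\ge\frac r{\sqrt5}\ge\frac{d(x,y)}{24\sqrt5}.$$

**Upper bound.** Put $\gamma_r(x)=\log\big(|B(x,64r)|/|B(x,r)|\big)$. The sum over dyadic $r$ telescopes to $\sum_r\gamma_r(x)=6\log n$.

If $f_{r,m}(x)\ne0$, then by property 1 some $a\in A_{r,m}$ has $d(x,a)<r$. Then $B(x,r)\subset B(a,2r)$ and $B(a,38r)\subset B(x,64r)$, so $m<2\gamma_r(x)$. The powers of two below $2\gamma_r(x)$ sum to at most $4\gamma_r(x)$. Therefore
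$$\sum_{(r,m):\,f_{r,m}(x)\ne0}m\le24\log n .$$
Only maps that are nonzero at $x$ or at $y$ contribute to $F(x)-F(y)$. By property 2,
$$\|F(x)-F(y)\|_2^2\le9M^2\cdot48\log n\cdot d(x,y)^2.$$

The distortion of $F$ is thus at most $24\sqrt{5\cdot9\cdot48}\;M\sqrt{\log n}\le1200\,M\sqrt{\log n}$. By Lemma 3, we may take $M=\sqrt{p-1}$ when $X\subset L_p$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

This section is not needed for Theorem 1. Both parts of Theorem 2 follow from one partition of unity. Recall that $L=\sqrt{p\log\lambda}$, and put $U_r=\{x\in L_p:d(x,D)\le r\}$.

**Lemma 6.** *For every $r>0$ there are a countable set $N\subset D$ and finitely supported probability vectors $(\nu_x)_{x\in U_r}$ on $N$ such that $\nu_x$ is supported in $B(x,5r)$ and*
$$\|\nu_x-\nu_y\|_1\lesssim L\,d(x,y)/r.$$

*Proof.* Let $N$ be a maximal subset of $D$ with pairwise distances greater than $r$. It is countable because $L_p$ is separable. A ball in $D$ of radius $16r$ is covered by $\lambda^5$ balls of radius $r/2$, so it contains at most $\lambda^5$ points of $N$. Greedy coloring gives $c:N\to[\lambda^5]$ such that distinct points within distance $10r$ have different colors. In particular, $c$ is injective on every set $N\cap B(x,5r)$, and these sets are finite.

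Give each $x\in U_r\setminus N$ the color of a point of $N$ within distance $3r$. Lemmas 3 and 4 provide vectors $\mu_x$ with $\mu_x\big(c(N\cap B(x,4r))\big)\ge4/5$. By Cauchy–Schwarz they satisfy
$$\|\mu_x-\mu_y\|_1\le2\big\|\sqrt{\mu_x}-\sqrt{\mu_y}\big\|_2\lesssim L\,d(x,y)/r.$$

For $a\in N$ put
$$\theta_x(a)=\min\{1,(5-d(x,a)/r)_+\},\qquad u_x(a)=\theta_x(a)\,\mu_x(c(a)).$$
Then $\|u_x\|_1\ge4/5$. The coloring is injective on the support of $\theta_x$, and at most two-to-one on the union of the supports of $\theta_x$ and $\theta_y$. Hence
$$\begin{aligned}\|u_x-u_y\|_1&\le\sum_a\theta_x(a)\,|\mu_x(c(a))-\mu_y(c(a))|+\sum_a|\theta_x(a)-\theta_y(a)|\,\mu_y(c(a))\\&\le\|\mu_x-\mu_y\|_1+2d(x,y)/r.\end{aligned}$$
Take $\nu_x=u_x/\|u_x\|_1$. Then $\|\nu_x-\nu_y\|_1\le\frac52\|u_x-u_y\|_1$, as required. ∎

### Proof of (a)

Apply Lemma 6 with $r=\Delta/10$. Let $(E_a)_{a\in N}$ be independent exponential variables of mean one, on a complete probability space. Assign $x\in U_r$ to the point $\alpha(x)\in N$ that maximizes $\nu_x(a)/E_a$, breaking ties by a fixed enumeration of $N$. The cluster $\alpha^{-1}(a)$ lies in $B(a,5r)$, so its diameter is at most $\Delta$.

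Fix $x,y$, and let $\ell=\min\{\nu_x,\nu_y\}$ and $v=\max\{\nu_x,\nu_y\}$ coordinatewise. Suppose $\ell(a)>0$. If $\ell(a)/E_a>v(b)/E_b$ for all $b\ne a$, then $\alpha(x)=\alpha(y)=a$. This condition holds with probability
$$\frac{\ell(a)}{\ell(a)+\sum_{b\ne a}v(b)}\ge\frac{\ell(a)}{\|v\|_1}.$$
Summing over $a$ and using $\|v\|_1\ge1$, we obtain
$$\mathbb P[\alpha(x)\ne\alpha(y)]\le1-\frac{\|\ell\|_1}{\|v\|_1}\le\|\nu_x-\nu_y\|_1\lesssim L\,\frac{d(x,y)}\Delta.$$

The definition of a random partition in [16] also requires that the event that a given cluster meets a given closed set be measurable. Here this holds for every set $W\subset U_r$. Fix $a\in N$ and put
$$G=\sup_{x\in W:\ \nu_x(a)>0}\ \ \min_{b\ne a:\ \nu_x(b)>0}\ \frac{\nu_x(a)E_b}{\nu_x(b)},$$
with $\sup\emptyset=0$ and $\min\emptyset=\infty$. This is a lower semicontinuous function of $(E_b)_{b\ne a}$, so it is measurable and independent of $E_a$. The event that $\alpha^{-1}(a)$ meets $W$ lies between $\{E_a<G\}$ and $\{E_a\le G\}$, which differ by a null set. So the event is measurable. In particular, the partition restricts to a random partition of any subset of $U_r$. ∎

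### Proof of (b)

Extend the given $1$-Lipschitz map $f$ to $\overline D$ by continuity. Write $\delta(x)=d(x,D)$, and let $\nu^k$ be the family from Lemma 6 with $r=2^k$. When $\delta(x)>0$, define
$$\varphi_k(x)=\big(1-|\log\delta(x)+2-k|\big)_+,\qquad \sigma_x=\sum_{k\in\mathbb Z}\varphi_k(x)\,\nu^k_x .$$
The numbers $\varphi_k(x)$ sum to one, and at most two of them are nonzero. If $\varphi_k(x)\neq0$, then $2\delta(x)<2^k<8\delta(x)$, so $\nu_x^k$ is defined. When $\delta(x)=0$, let $\sigma_x$ be the point mass at $x$.

In both cases $\sigma_x$ is a finitely supported probability measure on $\overline D\cap B(x,40\delta(x))$. The map
$$F(x)=\sum_a\sigma_x(a)f(a)$$
extends $f$. To bound its Lipschitz constant, take $x,y$ with $\delta(y)\le\delta(x)$.

*Case 1: $d(x,y)\ge\delta(x)/2$.* Any point in the support of $\sigma_x$ is within $80\delta(x)+d(x,y)\le161\,d(x,y)$ of any point in the support of $\sigma_y$. Hence $\|F(x)-F(y)\|\le161\,d(x,y)$.

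*Case 2: $d(x,y)<\delta(x)/2$.* Now $\delta(y)>\delta(x)/2$. At most four indices $k$ have $\varphi_k(x)+\varphi_k(y)>0$, and each of them satisfies $2^k>2\delta(y)>\delta(x)$. For these indices both $\nu_x^k$ and $\nu_y^k$ are defined, and
$$\|\nu^k_x-\nu^k_y\|_1\lesssim L\,\frac{d(x,y)}{\delta(x)},\qquad|\varphi_k(x)-\varphi_k(y)|\le\log\frac{\delta(x)}{\delta(y)}\lesssim\frac{d(x,y)}{\delta(x)}.$$
Thus $\|\sigma_x-\sigma_y\|_1\lesssim L\,d(x,y)/\delta(x)$. Both supports lie in $B(x,41\delta(x))$. Fixing a point $z$ in one of them, we conclude that
$$\|F(x)-F(y)\|=\Big\|\sum_a\big(\sigma_x(a)-\sigma_y(a)\big)\big(f(a)-f(z)\big)\Big\|\le82\,\delta(x)\,\|\sigma_x-\sigma_y\|_1\lesssim L\,d(x,y).\qquad∎$$
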